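# Planar posets have bounded Boolean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boolean dimension of posets with planar cover graphs is bounded by an absolute constant. This answers a 1989 question of Nešetřil and Pudlák. It follows that planar digraphs have reachability labels of O(log n) bits, which is optimal and improves Thorup's O(log² n). Both results hold on every fixed surface. The main new ingredient is a second theorem: relations of bounded twin-width have bounded Boolean dimension.

## 1. Introduction

The *Boolean dimension* of a binary relation R on a finite set is the least d for which there are linear orders ≤₁,…,≤_d and a Boolean function φ with

R(p,q) = φ([p ≤₁ q],…,[p ≤_d q]) for all p, q.

For a poset, requiring φ to be a conjunction gives the usual dimension.

Joret, Micek, Trotter, Wang and Wiechert [12] proved that dimension is bounded when the cover graph has treewidth 2. By Kelly's examples [13], this fails for treewidth 3 and for planar posets. Nešetřil and Pudlák [15] asked whether planar posets nevertheless have bounded Boolean dimension. The best previous results are these.

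- Boolean dimension is bounded for cover graphs of bounded treewidth (Felsner, Mészáros and Micek [8]), and more generally for posets of bounded cliquewidth (Joret, Micek, Pilipczuk and Walczak [11]).
- It is at most 10 for posets with a planar cover graph and a unique minimal element (Blake, Micek and Trotter [2]).
- For planar cover graphs, dimension is polynomially bounded in the size of a largest standard example (Blake, Hodor, Micek, Seweryn and Trotter [1]).
- Planar digraphs have reachability labels of O(log² n) bits (Thorup [17]).

The October 2026 revision of [2] lists the Nešetřil–Pudlák question and the existence of O(log n)-bit labels as open. We settle both.

**Theorem 1.** For every g there is a constant d such that every poset whose cover graph has Euler genus at most g has Boolean dimension at most d. More generally, the bound holds for reachability in every acyclic digraph of Euler genus at most g.

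**Corollary 2.** For fixed g, the vertices of every n-vertex digraph of Euler genus at most g can be given labels of O(log n) bits so that the labels of u and v alone determine whether u reaches v.

To deduce this, contract the strong components and label each vertex by φ and its positions in the d orders. A directed path needs n distinct labels, so the bound is optimal up to a constant factor.

**Theorem 3.** Every class of binary relations of bounded twin-width has bounded Boolean dimension.

Theorem 3 extends the cliquewidth theorem of [11] and is proved in Section 3. It does not directly imply Theorem 1, since planar posets contain all two-dimensional posets as subposets and so have unbounded twin-width. Section 4 reduces planar reachability to boundedly many order comparisons and relations of bounded twin-width. Section 5 treats surfaces. The constants are very large and we do not estimate them.

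## 2. Preliminaries

Throughout, *bounded* means bounded in terms of the bounds in the hypotheses, independently of the size of the ground set. Hypotheses on families are uniform over the family.

### Results used

A *t-division* of a matrix partitions its rows into t intervals and its columns into t intervals, giving t² *zones*. It is a *t-grid* if every zone contains a 1. A zone is *mixed* if it has two different rows and two different columns. We use twin-width only through (T1)–(T3) below.

- **(MT)** [14] An n×n 0/1-matrix with no t-grid has at most c_t·n ones. At most C_tⁿ permutation matrices of order n have no t-grid.
- **(T1)** [5] The ground set of a relation of bounded twin-width can be ordered so that, for a bounded t, its matrix has no t-division with all zones mixed.
- **(T2)** [5] In binary structures of bounded twin-width, with boundedly many unary predicates added, a fixed first-order formula φ(p,q) defines relations of bounded twin-width.
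- **(T3)** [4] An ordered binary structure has bounded twin-width if, for a bounded k, its matrix has no k-division in which every zone has at least k different rows or at least k different columns.

### Simple relations

Call a relation on V *simple* if its value on distinct p,q is determined by how p and q compare in boundedly many linear orders. Two opposite orders detect equality, so this means bounded Boolean dimension. A relation specified only on some pairs is simple if it has a simple extension.

Boolean combinations of simple relations are simple. So is the ancestor relation of a rooted tree, by preorder and postorder. We need three more standard facts (compare [8]).

**(S1)** *Unary predicates of p or q are simple.* For P ⊆ V, fix orders on P and V∖P. Use three orders: P followed by V∖P; V∖P followed by P; and P reversed followed by V∖P. They determine whether p ∈ P and whether q ∈ P.

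**(S2) Substitution.** *Let V be the leaf set of a rooted tree, and give each node J a simple relation R_J on its children. For distinct leaves p,q, let J = p∧q be their lowest common ancestor, and let Y,Y′ be its children towards p,q. Then (p,q) ↦ R_J(Y,Y′) is simple.*

Indeed, combine the i-th orders at all nodes lexicographically. The Boolean function used at J is described by boundedly many bits. Each bit is revealed by comparing a fixed lexicographic order with the one obtained by reversing the children wherever the bit is 1. In particular, disjoint unions of simple relations are simple.

**(S3)** *If R is simple on W and π: V → W is any map, then R(π(p),π(q)) is simple.* Apply (S2) to the fibres of π, and (S1) within each fibre. In particular, when p and q range over disjoint sets, we may apply unrelated maps to them.

## 3. Bounded twin-width

### 3.1 Compatible orders

Two linear orders on a set are *compatible* if the permutation matrix they define has no t-grid, for a bounded t. Equivalently, the permutation avoids a pattern of bounded length. Compatibility survives restriction and reversal, and has the following properties.

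- **(C1)** Orders compatible on each class of a partition into boundedly many classes are compatible. This follows from the bipartite Ramsey theorem.
- **(C2)** Compatibility is transitive, with a worse bound. By (MT), the composed permutation has at most C_t²ⁿ patterns of length n, which is less than n! for large n.
- **(C3)** Two lexicographic orders on the leaves of a tree are compatible if their orders on the children of each node are. Indeed, every pattern is contained in a pattern with no nontrivial set of entries consecutive in both orders. An occurrence of the latter lies in distinct children of one node.

Fix an ordered set (V,<). A function V → ℝ is *tame* if it is weakly increasing along some order compatible with <. A relation is *good* if it is a Boolean combination of boundedly many comparisons f(p) < g(q), with f and g tame.

Unary predicates are good by (C1). By (C2), we may replace < by any compatible order. By (C3), tameness and goodness are preserved when an argument is composed with a weakly monotone map.

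The next lemma is the merging argument of Guillemot and Marx [9].

**Lemma 4.** Let M be a matching on an ordered set whose adjacency matrix has no t-grid. The set can be cut into singletons, one cut at a time, so that at every stage each of the current intervals (*parts*) is joined by M to at most c₀ parts, with c₀ bounded.

*Proof.* Work backwards from the singletons. With k ≥ 2 parts, the quotient matrix has no t-grid, so it has at most c_t·k ones. Some two consecutive rows therefore have at most 3c_t ones together. Merge those two parts. No other part gains neighbours. ∎

**Lemma 5.** On distinct pairs, a good relation is determined by boundedly many orders compatible with <. In particular, it is simple.

*Proof.* Consider one comparison f(p) < g(q). Without changing it, perturb f and g so that all 2|V| values are distinct and the induced orders are compatible with <. The *arcs* {f(p),g(p)} form a matching on the values. Apart from zero rows and columns, its matrix is the union of a grid-free permutation matrix and its transpose. By Ramsey's theorem, Lemma 4 applies.

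Let s(p) be the position of the first cut separating the ends of arc p. A cut made in a part Q *conflicts* with an earlier cut s(p) if arc p has an end in Q. The other end then lies in another part, and that part determines s(p). So each cut conflicts with at most c₀ earlier cuts.

Colour the cuts greedily so that conflicting cuts differ. Colour p by the colour of s(p) and the sign of f(p)−g(p). The orders in (S1) detect these colours, and can be taken compatible with < by (C1).

For each colour, take the order that places points of that colour at their f-values and all other points at their g-values. These orders are compatible with <, and they decide all differently coloured pairs.

Now let p,q have the same colour. If their arcs intersect as intervals, the common sign decides whether f(p) < g(q). If the arcs are disjoint, the f-order decides it.

When s(p) ≠ s(q), the arc cut earlier has no end inside the other. Hence the arcs intersect exactly when they are nested or s(p) = s(q). The f-order and g-order detect nesting.

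To detect s(p) = s(q), sort the colour class by s, breaking ties by decreasing left endpoint ℓ. Relative to the ℓ-order, this avoids the pattern 231. Otherwise some p,q,r satisfy

ℓ(p) < ℓ(q) < ℓ(r) < s(r) ≤ s(p) < s(q).

Then arc q spans s(p), so it was cut before arc p, yet it has an end inside arc p. This is impossible. The sorted order is therefore compatible with <. By (C3), so is the order with ties reversed, and the two together detect ties. ∎

Part (b) of the next lemma is a finite-state argument of the kind used in [8, 11].

**Lemma 6.** Consider a rooted tree with leaf set V in which each node, identified with its set of leaves, is an interval of <.

(a) Statement (S2) holds with "good" in place of "simple".

(b) Suppose each node Y has a list of m functions φ_{Y,j}: Y → 𝔽₂, with m bounded. Suppose the restriction of each to any child equals a function in that child's list plus a constant. Fix i ≥ 0 and j. Then (p,q) ↦ φ_{Y,j}(p) is good, where Y is the node i steps below p∧q towards p.

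*Proof.* (a) Repeat the proof of (S2), using Lemma 5 and (C3).

(b) We may assume i = 0. To see this, add to each list the functions obtained by pasting together the j-th functions of the descendants i′ levels below, for i′ ≤ i, using 0 where there is no such descendant.

Store the functions, up to additive constants, in m slots, working down from the root. On passing to a child, restrict all stored functions. Among slots whose restrictions agree up to a constant, keep the one occupied longest, breaking ties by slot number. *Vacate* the others, recording for each the surviving slot and the constant. Refill the vacated slots from the child's list so that the whole list is represented.

We evaluate the function in slot j at Y = p∧q on p. If slot j is never vacated on the way down to p, the value is a unary predicate of p. Otherwise, the first record for j points to a more senior slot j′, whose occupant has been in place since Y. The value is that of slot j′ at Y plus the recorded constant. Seniority increases, so this recursion terminates.

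It therefore suffices to know the correspondence between list and slots at Y, and the first record for each slot below Y towards p. The former is given by (a). For the latter, keep only the root, the leaves and the nodes where that slot is vacated. In this contracted tree, the record is a label of the child of p∧q towards p, so (a) applies again. ∎

### 3.2 Counting points in a quadrant

Fix compatible orders < and ≺ on V. A *slab* is an interval of <. The *hull* of a set is the smallest ≺-interval containing it. Its *gaps* are the ≺-intervals into which it cuts the other points.

**Lemma 7.** There is a bounded c such that any family of disjoint slabs can be coloured with c colours, and each slab partitioned into at most c *blocks*, with the following property. Of any two slabs of the same colour, one avoids the hulls of all blocks of the other.

*Proof.* Give singleton slabs their own colour. Place a copy of (V,≺) after (V,<), match the two copies of each point, and apply Lemma 4.

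A slab is *born* when its first copy is first cut. Just before that, its first copy lies in one part, so its second copy lies in at most c₀ parts. These define its blocks. Those parts are joined to at most c₀² parts, each meeting the first copies of at most two slabs born earlier. So at most 2c₀² earlier slabs meet the hulls of its blocks. Colour greedily in order of birth. ∎

Call two disjoint slabs *entangled* if some ≺-increasing sequence of length 2c+2 alternates between them. By Lemma 7, at most c slabs can be pairwise entangled. If two disjoint slabs are not entangled, each meets at most c+1 gaps of the other.

Let 𝒫 be a partition of a slab into slabs, called *strips*. Given weights w: V → 𝔽₂, define, for p,q ∈ V,

F_𝒫(p,q) = Σ { w(r) : r ≺ q, and r lies in a strip entirely before p in < }.

**Lemma 8.** Let disjoint slabs J have partitions 𝒫_J such that each F_{𝒫_J} is good for all weights. Then the relation equal to F_{𝒫_J}(p,q) for p ∈ J, and to 0 for p in none of the slabs, is good.

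*Proof.* The sums are additive in w. By Lemma 7 we may assume that w is supported on one block B_J of each J, and that of any two of these blocks, one avoids the hull of the other. Minima and maxima below refer to ≺.

The ≺-ranks of min B_J and max B_J are tame functions of p ∈ J. So we can test whether q lies before, in or after H_J = (min B_J, max B_J]. Before H_J the sum is 0. After H_J it depends only on p.

Cut H_J into *pieces* (u⁻,u], where u⁻,u are consecutive in B_J. For q in such a piece, F_{𝒫_J}(p,q) = F_{𝒫_J}(p,u). This is a Boolean combination of tame comparisons f_J(p) < g_J(u), and the Boolean function used is unary information about p. It remains to turn the i-th comparisons, for all J, into a single comparison.

The nonempty H_J and their pieces form a laminar family. They define a tree with leaf set V in which the children of H_J are its pieces. For each p ∈ J, add a new leaf p* as a child of H_J. Consider two lexicographic orders, which use ≺ at all nodes other than the H_J.

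- The first puts at H_J the leaves p* in the order <, followed by the pieces in the order ≺.
- The second sorts these children by the values f_J(p) and g_J(u). It breaks ties by putting pieces first, and otherwise along orders witnessing tameness.

The two orders are compatible by (C1)–(C3). The first restricts to ≺ on V. It sorts the new leaves by min B_J and then by <, which is compatible with <. Hence the positions f(p) of p* and g(q) of q in the second order are tame functions, where f is constant on points without a new leaf. For p ∈ J and q in the piece (u⁻,u] of H_J, we have f(p) < g(q) exactly when f_J(p) < g_J(u). ∎

The following induction adapts the *delayed decompositions* of [3, 6].

**Proposition 9.** F_𝒫 is good for every 𝒫 and w.

*Proof.* Let κ(𝒫) ≤ c be the largest number of pairwise entangled slabs that are each a union of at least two strips. We use induction on κ.

One strip contributes a product of two unary predicates, so partitions with at most four strips are trivial. This includes κ = 0.

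Let I be the slab partitioned by 𝒫. Remove the first two and last two strips, leaving I°, and let F be the sum over the remaining strips. It suffices to show that F is good on I°×I°. Indeed, for p before I°, or p after I°, it depends only on q. Also, q can be replaced by the first point of I° at or after q in ≺, and if there is none, F depends only on p.

**The tree.** We build a tree with root I°. Let J be a node consisting of at least two strips. Let O(J) be the part of I before J if the depth of J is even, and the part after J if it is odd.

Partition J into at least two slabs, each either a strip or a union of strips not entangled with O(J). Choose such a partition 𝒫_J with fewest members, and make these the children of J.

If there are more than two children, the union of any two consecutive ones is entangled with O(J). Since O(J) contains at least two strips, it can be added to any family counted by κ(𝒫_J). Thus κ(𝒫_J) < κ(𝒫). In either case, F_{𝒫_J} is good for all weights.

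A node consisting of one strip has its singletons as children. Extend these by paths of singleton nodes, so that all leaves have equal depth and lie at least four levels below every branching node. For nodes J within one strip, put F_{𝒫_J} = 0.

**Boundedly many types.** Let Y have depth at least 3, with parent Y₁, grandparent Y₂ and great-grandparent Y₃. If Y is not a singleton, then Y₁ and Y₂ each contain at least two strips. So Y is entangled with neither O(Y₂) nor O(Y₃), and these two sets cover I∖Y₃. Thus Y always meets boundedly many gaps of I∖Y₃.

List ∅, Y and the sets {x ∈ Y : x ≺ θ}, for θ ∈ I∖Y₃, as a chain

∅ = D₀(Y) ⊆ … ⊆ D_m(Y) = Y,

with m bounded and repetitions allowed. For x ∈ Y put

χ_{Y,α}(x) = [x ∈ D_α(Y)],

ω_{Y,α}(x) = Σ { w(r) : r ∈ D_α(Y) lies in a strip before x }.

The intersection of D_α(Y) with a child belongs to that child's chain. Hence these functions satisfy the hypothesis of Lemma 6(b), if we put zero functions at depths less than 3.

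Choose y_β(Y) ∈ D_β(Y)∖D_{β−1}(Y), or any point of Y if this difference is empty.

**Pairs p < q in different strips.** Let J = p∧q. Let J = J₀, J₁, J₂, J₃, J₄ = Y be the path towards p, and let Y′ be the node four steps below J towards q.

By Lemma 6, good relations determine the depth of J modulo 4, all values ω_{Y,α}(p), and the index β with q ∈ D_β(Y′)∖D_{β−1}(Y′). So we may fix the residue and β. Put p′ = y_β(Y) and q′ = y_β(Y′).

The points q and q′ compare alike in ≺ with every point outside the child of J containing them. Hence F(p,q) = F(p,q′). Splitting the sum gives

F(p,q) = Σ { w(r) : r ∈ I° before J, r ≺ q′ } + Σ_{i=0}^{3} F_{𝒫_{J_i}}(p′,q′) + ω_{Y,α}(p),

where α is the largest index such that all of D_α(Y) precedes q′ in ≺.

For fixed J, regard the first two sums and α as functions of (Y,Y′), on the nodes four levels below J.

- The first sum depends only on Y′.
- Each term of the second sum is good by Lemma 8, because Y ↦ y_β(Y) is monotone.
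- The index α is determined by the tame comparisons max D_α(Y) ≺ y_β(Y′), together with the unary information of which D_α(Y) are empty.

Apply Lemma 6(a) to the tree that keeps the root, the leaves and the levels of the fixed residue. It follows that F agrees with a good relation on these pairs.

**The other pairs.** If p,q share a strip, then F(p,q) = F(q,q) is unary. If the strip of p is later, let p⁻ be the last point of the strip preceding that of p. Let F* be defined like F, with < reversed. Then

F(p,q) = Σ { w(r) : r ∈ I°, r ≺ q } + F*(p⁻,q).

The last term is covered by the preceding cases with < reversed, and p ↦ p⁻ is monotone. Finally, comparing strip indices is good, so the cases can be combined. ∎

### 3.3 Proof of Theorem 3

Let M be the n×n matrix of the relation, ordered as in (T1) and viewed over 𝔽₂. Call (i,j) a *corner* if

M(i,j) + M(i+1,j) + M(i,j+1) + M(i+1,j+1) = 1.

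A zone containing these four entries is mixed. So the corners have no 2t-grid, since merging its intervals in pairs would contradict (T1).

Let V consist of the points (i+½, j+½) of weight 1, for all corners (i,j), and the points (i,i) of weight 0. Let < and ≺ be the lexicographic orders giving priority to the first and second coordinate, respectively.

These orders agree on the points of weight 0. They also agree on each horizontal or vertical line. So in a k-grid of the permutation on the points of weight 1, with k ≥ 2, no two row intervals lie within a single line, and neither do two column intervals. Keeping every third interval therefore gives a grid of corners. By (C1), the orders are compatible.

Let 𝒫 partition V into singletons. Telescoping gives

M(i,j) = M(i,1) + M(1,j) + M(1,1) + F_𝒫((i,i),(j,j)).

By Proposition 9, Lemma 5 and (S1), M is simple. ∎

We use Theorem 3 through the following consequence. Call a relation R on an ordered set *Monge* if (p,q′) ∈ R whenever (p,q),(p′,q′) ∈ R, the four elements are distinct, and {p,q} alternates with {p′,q′}. An equivalence relation with no two alternating classes is Monge.

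**Lemma 10.** In an ordered set with boundedly many Monge relations and unary predicates, every fixed first-order formula φ(p,q) defines a simple relation.

*Proof.* Consider a 6-grid of a Monge relation R. Either the first three row intervals precede the last three column intervals, or the same holds with rows and columns exchanged. So there are disjoint row intervals X_i and column intervals Y_i in the cyclic order X₁,X₂,X₃,Y₁,Y₂,Y₃.

Let (p,q),(p′,q′) ∈ R ∩ (X₂×Y₂), with p before p′. Pick (p₁,q₁) ∈ R ∩ (X₁×Y₁). The Monge property gives first (p,q₁) ∈ R and then (p,q′) ∈ R. If p is after p′, use X₃×Y₃ instead. Thus R ∩ (X₂×Y₂) is a product set, and this zone has at most two different rows and two different columns.

So every 6-division of a Monge relation has such a zone. By the bipartite Ramsey theorem, the whole structure satisfies the hypothesis of (T3). Apply (T2) and Theorem 3. ∎

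## 4. Plane digraphs

From now on digraphs are acyclic, parallel edges are allowed, and u ≤ v means that u reaches v. We write U(S) and D(S) for the upset and downset generated by S. The subgraph induced by {u : x ≤ u ≤ z} is G[x,z]. Faces are open sets.

We will cover reachability by boundedly many *tests*. Each test is a simple relation that implies reachability.

### 4.1 Unfolding and faces

We use the *unfolding* of Thorup [17] and Streib and Trotter [16]. In a connected digraph with a chosen vertex v, put

K₋₁ = ∅, K₀ = U(v), K₁ = D(K₀), K₂ = U(K₁), …,

and let L_j = K_j∖K_{j−1}. Each K_j with j ≥ 0 is connected. It is an upset for even j and a downset for odd j. Every edge between different layers goes from an odd layer to an adjacent even layer.

**Lemma 11.** Let x be a vertex of a plane digraph G.

(a) For z > x, the boundary walk of each face of G[x,z] consists of two directed paths with a common first vertex (its *source*) and a common last vertex (its *sink*). The paths may overlap.

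(b) Each u > x can be assigned incoming edges λ(u), ρ(u) of G[x,u] with the following property. For every z > x, the boundary path with the outer face of G[x,z] on its left consists of λ-edges, and the other consists of ρ-edges.

(c) If u ≥ x lies in a face Φ of G[x,z], then Φ contains U(u) and all of G[x,u] outside G[x,z].

*Proof.* (a) Let G[x,z] have n vertices, e edges and f faces. Each vertex other than x,z has at least two angles between an incoming and an outgoing edge. By acyclicity, each face has at least two angles of the other kind. There are 2e = 2(n−2)+2f angles in total, so each face has exactly two of the latter kind.

(b) If u lies on the outer face of G[x,u], that face has exactly one angle at u, by (a). Let λ(u) and ρ(u) be the edges into u having that face on their left and right, respectively. Otherwise choose arbitrarily. The assertion follows because, for u ≤ z, the outer face of G[x,z] is contained in that of G[x,u].

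(c) No vertex of U(x)∖D(z) reaches G[x,z]. ∎

### 4.2 Entering a tree

Let T be a rooted tree in a plane graph. Its *contour* is the ordered set obtained by walking around T from the root. It lists the ends at T of the edges not in T. It also has markers v⁻ and v⁺ at the start of the first visit and the end of the last visit to each vertex v.

Belonging to the same vertex is a Monge relation on the contour. A vertex v is an ancestor of z, allowing v = z, exactly when z⁻ ∈ [v⁻,v⁺]. So ancestry is first-order definable in the setting of Lemma 10, with z represented by z⁻.

**Lemma 12.** In a plane digraph, let T be a tree directed away from its root, and let A be a vertex set disjoint from T. Write a ⇝ z if a directed path from a runs within A, takes an edge into T, and then follows T to z. This relation is simple on A×V(T).

*Proof.* Keep only T, the edges within A, and the edges from A to T. Subdivide the latter, and let E be the set of new vertices. Delete the vertices of A that do not reach E, and let H be the digraph induced by A∪E. Its sinks are exactly E. Upsets and downsets below are taken in H.

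Regard E as a subset of the contour of T. By planarity:

(∗) Disjoint connected subgraphs of H do not contain alternating pairs of elements of E.

If e ∈ E points to v ∈ T, put I(e) = [v⁻,v⁺], an interval containing e. Then a ⇝ z exactly when z⁻ ∈ I(e) for some e ∈ U(a)∩E.

Unfold each component of H from a sink. All of E lies in even layers. A path from a to e ∈ E is of one of two kinds, with j even:

1. a ∈ L_j ∪ L_{j+1} and e ∈ L_j;
2. a ∈ L_{j+1} and e ∈ L_{j+2}.

**First kind.** Partition each E∩L_j into *classes* according to the components of H−K_{j−1}. Any two classes lie in disjoint connected subgraphs. For classes from different layers of one component, this holds because the earlier class lies in its connected set K_j. By (∗), belonging to the same class is a Monge relation.

For a ∈ L_j ∪ L_{j+1}, the set U(a) is connected and avoids K_{j−1}. So S = U(a)∩E∩L_j lies in one class C. If j = 0, then C is a singleton. Otherwise K_{j−1} ∪ D(C∖S) is connected and avoids U(a). By (∗), S is a cyclic interval of C. Hence S is a union of at most two sets C∩[l,r], with l,r ∈ C.

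For such a set, we must decide whether z⁻ ∈ I(e) for some e ∈ C∩[l,r].

- If z⁻ precedes l, it suffices to test the member e whose interval extends furthest left. This member depends only on a.
- If z⁻ follows r, argue symmetrically.
- Otherwise the condition is φ(l,z) ∨ φ(r,z). Here φ(u,z) says that some e in the class of u lies between u and z⁻, inclusive, and has z⁻ ∈ I(e).

All of these conditions are simple by Lemma 10 and (S3).

**Second kind.** Fix an even j. Let Q be obtained from H[K_{j+1}] by contracting K_j to a vertex y. Then y is the unique sink of Q. View the drawing on the sphere and place the point at infinity in T.

Apply Lemma 11 to Q with directions reversed. It assigns outgoing edges λ(u), ρ(u) to all u ∈ L_{j+1}. For a ∈ L_{j+1}, let σ(a) ≥ a be the source of the outer face of Q[a,y].

Consider a path of the second kind, continued into T, and let u be its last vertex in L_{j+1}. Then u ∈ Q[a,y], and the rest of the path avoids Q. So u is on the outer face of Q[a,y]. Hence u is reached from σ(a) using only λ-edges, or only ρ-edges.

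Fix one of λ and ρ, say λ, and one of the two even residues modulo 4. For every j of that residue, in every component of H, add to T:

- one outgoing edge of each vertex of L_j, where the vertices of E use their edges into T;
- the edge λ(u) of each u ∈ L_{j+1}.

Following added edges always leads to T, so the result is a tree T*. Root it at the root of T. For these j, the layers L_{j+2} avoid T*.

On the contour of T*, write ξ ⇒ ξ′ if a directed path starts with the edge end ξ, finishes with the edge end ξ′, and has no internal vertex in T*. Two such paths with alternating ends share an internal vertex. So ⇒ is Monge.

Use the following test for (a,z): there are an ancestor u ∉ T of σ(a) in T*, an ancestor v of z, and edge ends ξ at u and ξ′ at v, with ξ ⇒ ξ′. It implies a ⇝ z, and it is simple by Lemma 10 and (S3). The four choices of T* cover all paths of the second kind. ∎

### 4.3 Fans

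A *fan with base x* in a plane digraph G is a set X with x ∈ X ⊆ U(x), such that:

- x lies on the outer face of G[X];
- for every z ∈ X, all vertices of G[x,z] belong to X, and z lies on the outer face of G[x,z].

Its *cells* are the bounded faces of the graphs G[x,z], for z ∈ X. A cell with sink y is also a face of G[x,y].

Part (b) below follows the ideas behind the theorem of Trotter and Moore [18] on planar posets with a zero.

**Lemma 13.** Let X be a fan with base x.

(a) Any two cells are nested or disjoint.

(b) Reachability is simple on X.

(c) Reachability is simple on (V(G)∖U(x)) × X.

*Proof.* (a) Let Φ and Φ′ be intersecting bounded faces of G[x,z] and G[x,z′]. If z′ ∉ Φ, then Φ avoids G[x,z′] by Lemma 11(c), so Φ ⊆ Φ′.

If z′ ∈ Φ, then the outer face of G[x,z] avoids G[x,z′], and so lies in the outer face of G[x,z′]. Since z is in its closure, z ∉ Φ′. By the first case, Φ′ ⊆ Φ.

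(b) Pairs involving x are handled by unary predicates. For z ≠ x, let L(z) and R(z) be the λ-path and ρ-path bounding the outer face of G[x,z]. Both run from x to z.

Draw an auxiliary edge into x in the outer face of G[X]. The directed paths from x in G[X] form a tree under extension. Order the extensions of each path from left to right, that is, clockwise from its last edge. Rank all paths by postorder.

No edge of G[x,z] leaves L(z) on its left. So L(z) has the least rank among the paths in G[x,z]. Call this rank π_L(z), and define π_R symmetrically. We claim that p ≤ z exactly when

π_L(z) ≤ π_L(p), π_R(z) ≤ π_R(p), and every cell containing p contains z.

Necessity follows from minimality of the ranks and Lemma 11(c). Conversely, suppose p ≰ z, so that p lies in a face of G[x,z]. If that face is bounded, the third condition fails.

Otherwise, a path from x to p leaves G[x,z] at a vertex u, through an angle of the outer face. By symmetry, assume that this angle is on the left of L(z) or at z. Follow L(z) to u and then continue to p. This path lies in G[x,p] and has smaller rank than L(z). So the first condition fails.

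By (a), the third condition is an ancestor relation in the tree of cells, with the whole plane as root. Thus all three conditions are simple.

(c) For a ∉ U(x), let N(a) be the set of vertices at which directed paths from a first meet U(x). Suppose a ≤ z ∈ X∖{x}, and let Φ be the face of G[x,z] containing a. Then N(a) meets ∂Φ.

Suppose Φ is the outer face. Then N(a) meets L(z) or R(z). These are the root paths of z in the trees formed on X by the λ-edges and the ρ-edges. Two applications of Lemma 12, with A = V(G)∖U(x), cover this case.

Suppose Φ is a cell. Let Φ* be the largest cell containing a whose boundary meets N(a), and choose p(a) ∈ N(a)∩∂Φ*. This choice does not depend on z. Some path from a to p(a) avoids U(x) until its end, so p(a) lies in the closure of Φ. Since Φ ⊆ Φ*, it does not lie in Φ. Hence p(a) ∈ ∂Φ and p(a) ≤ z. The test p(a) ≤ z is simple by (b) and (S3). ∎

### 4.4 A tree of fans

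The next decomposition is related to the shadows and reversing elements of [2] and the frames of [10].

**Proposition 14.** Let s be a vertex of a planar digraph G, and let B = U(s). Reachability is simple on the pairs (a,b) ∈ V(G)×B.

*Proof.* Draw G with s on the outer face. Pairs involving s are handled by unary predicates.

**Construction.** We build a tree of *regions* ν = (x,Ψ), where Ψ is open and all vertices on ∂Ψ belong to D(x). The root is (s, ℝ²∖{s}). Put

W_ν = U(x) ∩ Ψ,

Z_ν = {z ∈ W_ν : z lies on the outer face of G[x,z]}.

The children of ν are the pairs (y,Φ), where y ∈ Z_ν and Φ is a bounded face of G[x,y] with sink y.

No vertex strictly above x lies on ∂Ψ. So W_ν is an upset, and G[x,z] lies in Ψ∪{x} for every z ∈ W_ν.

Moreover, x lies on the outer face of G[W_ν∪{x}], and the bounded faces of these graphs G[x,z] lie in Ψ. This is clear for the root. Otherwise Ψ is a bounded face of some G[x′,x], and G[x′,x]−x is connected. So the complement of Ψ∪{x} is connected and unbounded, with x in its closure, which gives both assertions.

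We need three properties.

**(i)** *The sets W_μ, for the children μ of ν, partition W_ν∖Z_ν.*

Let b ∈ W_ν∖Z_ν, and let y be the sink of the outer face of G[x,b]. That face is also the outer face of G[x,y]. So y ∈ Z_ν, and b lies in a bounded face Φ of G[x,y]. A path from y to b shows that y ∈ ∂Φ, so y is its sink.

Conversely, let b ∈ W_μ for a child μ = (y,Φ). By Lemma 11(c), G[x,b] and G[x,y] have the same outer face. So b ∉ Z_ν, and b determines y and Φ. This proves (i).

Since each W_μ is an upset, Z_ν∪{x} is a fan. Its cells correspond to the children of ν, and we call them the cells of ν.

**(ii)** *Every b ∈ B lying in a cell of ν belongs to W_ν.* A path from s to b meets the boundary of the cell, whose vertices lie in U(x).

**(iii)** *If b ∈ W_μ for a child μ = (y,Φ) of ν, then Φ is the smallest cell of ν containing b.* Let b ∈ Φ′ ⊆ Φ, where Φ′ is a cell with sink y′. A path from y to b meets ∂Φ′, so y ≤ y′. The vertex y′ lies in the closure of Φ, but not in W_μ, by (i). Hence y′ ∈ ∂Φ. So y′ = y and Φ′ = Φ.

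For b ∈ W_ν, put z_ν(b) = b if b ∈ Z_ν, and z_ν(b) = y if b ∈ W_μ for the child μ = (y,Φ). Then z_ν(b) ≤ b. In the second case, a path to b from outside Φ meets ∂Φ. Therefore:

(∗∗) If a ≤ b ∈ W_ν and a ≰ z_ν(b), then b ∈ W_μ and a ∈ Φ for some child μ = (y,Φ) of ν.

Say that (a,b) *passes at ν* if b ∈ W_ν and a ≤ z_ν(b). This implies a ≤ b.

Form a tree 𝒯 as follows. The children of a region ν are nodes [z], for z ∈ Z_ν. The children of [z] are a leaf z and the child regions of ν of the form (z,Φ). Thus each b ∈ W_ν lies below [z_ν(b)].

**Pairs with a ∈ B.** Let ν(a) be the region with a ∈ Z_{ν(a)}. Passing at ν(a) is simple. To see this, use 𝒯 with each leaf z moved to be a child of its region, next to [z]. Compare a leaf child a with a child z or [z] by Lemma 13(b) and (S3), and apply (S2).

If a lies in a cell of ν(a), let μ(a) be the child region given by the smallest such cell.

Suppose a ≤ b but (a,b) does not pass at ν(a). Since W_{ν(a)} is an upset, (∗∗) gives a child μ = (y,Φ) with a ∈ Φ and b ∈ W_μ. Every cell of ν(a) containing a contains b, by Lemma 11(c). So μ = μ(a), by (iii). By (i) and (ii), a lies in no cell of μ. Hence (a,b) passes at μ(a), by (∗∗).

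To show that this second test is simple, fix a parity. In 𝒯, move the leaf a to be a child of μ(a), whenever μ(a) exists and the depth of ν(a) in the tree of regions has that parity. Each receiving region μ has the opposite parity. So, for z ∈ Z_μ, the set of leaves below [z] is unchanged.

A leaf a moved to μ = (y,Φ) is not in U(y), since a ∈ Φ∖W_μ. So Lemma 13(c) compares the moved leaves at μ with its children [z]. Apply (S2), once for each parity. Thus reachability is simple on B.

**Pairs with a ∉ B.** For any assignment of a region to each such a, passing at the assigned region is simple. Indeed, attach a to that region as a new leaf of 𝒯, and use Lemma 13(c) and (S2).

Suppose a ≤ b. Let ν_i = (x_i,Ψ_i), for i = 0,1,…, be the regions with b ∈ W_{ν_i}, starting at the root. Let j be the last index with a ∈ Ψ_j. By (∗∗), the pair passes at ν_j.

If a lies in no cell, then j = 0. Otherwise, choose a deepest region μ having a cell that contains a. Let Φ be the smallest such cell of μ, and let μ′ be the corresponding child. These choices depend only on a.

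- Suppose b ∉ Φ. A path from a to b meets one of the two boundary paths of Φ. Let p₁(a), p₂(a) ∈ B be the first vertices reachable from a on these paths, where they exist. Then p₁(a) ≤ b or p₂(a) ≤ b. These tests are simple by the preceding case and (S3).
- Suppose b ∈ Φ. By (ii), μ = ν_i for some i. We have j ≥ i because a ∈ Φ ⊆ Ψ_i, and j ≤ i+1 by the choice of μ. If j = i+1, then Φ ⊆ Ψ_j by minimality, so ν_j = μ′ by (iii). Thus (a,b) passes at μ or at μ′.

Boundedly many tests therefore cover all comparable pairs. ∎

### 4.5 Proof of Theorem 1 for planar digraphs

By (S2), we may assume that G is connected. Unfold it from a vertex v. For j ≥ 1, obtain G_j from G[K_{j+1}] by contracting K_{j−1} to a vertex s, and reversing all edges if j is odd. For j = 0, take G₀ = G[K₁] and s = v.

Each G_j is an acyclic digraph whose underlying graph is a minor of G. It satisfies U(s) = L_j∪{s}. Up to reversal, it has the same reachability on L_j∪L_{j+1} as G.

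Every comparable pair of G lies in L_j∪L_{j+1} and meets L_j, for some j. In G_j, the upper element of such a pair belongs to U(s). So these pairs form a simple relation, by Proposition 14. For j of a fixed parity, the sets L_j∪L_{j+1} are disjoint. Reachability in G is therefore a union of two simple relations. ∎

## 5. Surfaces

**Lemma 15.** Let C be a directed path in a digraph of bounded Euler genus. There is a simple relation that implies p ≤ q and holds whenever a directed path from p to q meets C.

*Proof.* Number the vertices along C. Let f(p) be the first index reachable from p, or +∞ if there is none. Let h(p) be the last index that reaches p, or −∞ if there is none. We must cover the pairs with f(p) ≤ h(q).

We use a bounded colouring. On differently coloured pairs, this comparison is simple by (S3), so it suffices to treat each colour class. Give one colour to C, one to the vertices with f = +∞, and one to the remaining vertices with h = −∞. These three classes are trivial.

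Every other vertex p has h(p) < f(p). Choose a directed path P_p from vertex h(p) of C, through p, to vertex f(p) of C. It meets C only at its ends. Colour p by the sides of C on which P_p starts and ends, and by the mod 2 homology class of the cycle formed by P_p and a segment of C.

If p,q have the same colour and P_p,P_q are disjoint, their ends alternate around a thin disc containing C exactly when the two cycles have odd intersection number. This depends only on the colour.

Consider two kinds of pairs in one colour class.

- *Nested pairs* satisfy h(p) < h(q) < f(q) < f(p). Their paths are disjoint, since a common vertex could be neither below nor above p.
- *Bad pairs* satisfy h(p) < h(q) < f(p) < f(q) and p ≰ q. Their paths are disjoint, since a common vertex would be above p and below q.

If the paths of this colour start and end on the same side of C, the ends alternate for bad pairs and not for nested pairs. If they start and end on opposite sides, the reverse holds. So the class cannot contain both kinds.

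If it has no bad pair, use the test "h(p) < h(q) and f(p) < f(q)". If it has no nested pair, then f and h are weakly increasing along a common linear order. The test f(p) ≤ h(q) is then good, and hence simple by Lemma 5. ∎

**Proof of Theorem 1.** As in Section 4.5, it suffices to treat the digraphs G_j. Every vertex of G_j reaches U(s). So G_j has a spanning tree rooted at s in which every root path is a union of at most two directed paths.

Embed G_j cellularly in a surface of Euler genus at most g. The tree–cotree decomposition [7] gives at most g non-tree edges such that deleting the root paths of their ends leaves a planar graph. Thus deleting at most 4g directed paths leaves a planar digraph. The planar case covers the comparabilities witnessed in that digraph, and Lemma 15 covers all the others. ∎

We leave open whether Theorem 1 extends to every proper minor-closed class of cover graphs.
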